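\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theoi}{Theorem}
\renewcommand{\thetheoi}{\Alph{theoi}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\def\Qp{\mathbb{Q}_p}
\def\Qb{\breve{\mathbb{Q}}_p}
\def\Cp{\mathbb{C}_p}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\Oh{\widehat{\mathcal{O}}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\G{\mathcal{G}}
\def\U{\mathcal{U}}
\def\X{\mathfrak{X}}
\def\Y{\mathfrak{Y}}
\def\DD{\mathbb{D}}
\def\an{\mathrm{an}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\Res{\mathrm{Res}}
\def\Gal{\mathrm{Gal}}
\def\Tr{\mathrm{Tr}}
\def\wt{\mathrm{wt}}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

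\title[Equivariant $p$-adic models of local Shimura towers]{Equivariant $p$-adic models of local Shimura towers: cell decomposition and obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fargues gave the Lubin--Tate tower an equivariant $p$-adic formal model at infinite level. For an arbitrary local Shimura datum $(G,b,\mu)$ we determine which closed subgroups of $G(\Qp)\times J_b(\Qp)$ act on such a model. The whole group does exactly when the datum comes from no proper Levi subgroup. The stable locus always has a fully equivariant model, decomposed over the building and defined at every finite level. For basic data we make the criterion explicit and compare the models of the two dual towers.

\medskip
\noindent\textsc{Résumé.} Pour une donnée de Shimura locale $(G,b,\mu)$, nous déterminons les sous-groupes fermés de $G(\Qp)\times J_b(\Qp)$ qui agissent sur un modèle formel $p$-adique de la tour. Le groupe entier convient si et seulement si la donnée ne provient d'aucun sous-groupe de Levi propre.
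\end{abstract}

\maketitle

\section*{General introduction}

In \cite{Far}, Fargues constructed a $p$-adic formal scheme whose generic fibre is the Lubin--Tate tower at infinite level. It carries an action of $\GL_n(F)\times D^\times$ and a descent datum, and it is glued from cells indexed by a Bruhat--Tits building. Following Faltings \cite{Fal}, a blow-up of it was then identified with a model of the Drinfeld tower \cite{FGL}.

The generic fibre of this picture has since been widely generalized. Scholze and Weinstein \cite{SW13,SW20} constructed the infinite level $\M_\infty$ of every local Shimura variety and proved the duality for basic data. Fundamental domains were found in further cases by Shen \cite{Shen} and Fargues \cite{FarRed}, and Mieda \cite{Mi} and Shram \cite{Shr} have determined when a quasi-compact one exists. As far as we know, the equivariant $p$-adic formal scheme has been obtained only for the Lubin--Tate and Drinfeld towers. We determine here exactly when it exists.

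Let $(G,b,\mu)$ be a local Shimura datum. As in Deligne's axioms, we require $\mu$ to be non-trivial on each $\Qp$-simple factor of $G^{\mathrm{ad}}$. The group $G$ and the prime $p$ are otherwise arbitrary, and $b$ need not be basic. Put $J=J_b$ and $\G=G(\Qp)\times J(\Qp)$. A \emph{Levi subdatum} is a local Shimura datum on a Levi subgroup $L\subset G$ which induces $(G,b,\mu)$. The split centre of $L$ then gives a diagonal subgroup $\Delta_L\subset\G$. The group $\Delta=\Delta_G$ acts trivially on $\M_\infty$, and we call a subset of $\G$ \emph{bounded} if it is relatively compact modulo $\Delta$. A \emph{$p$-adic model} is any $p$-adic formal scheme with the given generic fibre. It is \emph{cellular} if it is glued, like Fargues's, from limits of canonical models of affinoids of finite level.

\begin{theoi}\label{A}
Let $H$ be a closed subgroup of $\G$ containing $\Delta$. The following are equivalent.
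\begin{enumerate}
\item $\M_\infty$ has an $H$-equivariant $p$-adic model.
\item $\M_\infty$ has an $H$-equivariant cellular model.
\item $H/\Delta$ acts properly on $\M_\infty$.
\item $H\cap\Omega\Delta_L\Omega$ is bounded for every Levi subdatum and every compact $\Omega\subset\G$.
\end{enumerate}
In particular, $\M_\infty$ has a $\G$-equivariant $p$-adic model if and only if there is no Levi subdatum with $L\neq G$. Conditions \textup{(1)--(3)} remain equivalent for any $H$-stable partially proper open subspace of $\M_\infty$.
\end{theoi}

The obstruction disappears on the locus $\M_\infty^s$ where the period is stable (Definition \ref{stable}).

\begin{theoi}\label{B}
For every datum, $\M^s_\infty$ has a $\G$-equivariant cellular model $\X$ with the following properties.
\begin{itemize}
\item[(a)] $\X$ is covered by open subschemes $\mathfrak D_a$, indexed equivariantly by the vertices of the building of $\G/\Delta$. Several $\mathfrak D_a$ have a common point only if their indices are vertices of one facet.
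\item[(b)] $\X=\varprojlim_K\X_K$, where $K$ runs through all compact open subgroups of $G(\Qp)$. Each $\X_K$ is a normal $p$-adic model, locally of finite type, of the whole of $\M^s_\infty/K$, and the transition maps are finite.
\item[(c)] The Weil descent datum extends to $\X$.
\end{itemize}
One has $\M_\infty^s=\M_\infty$ if there is no Levi subdatum with $L\ne G$, and $\M^s_\infty$ is dense whenever $b$ is basic.
\end{theoi}

Let $c$ denote the Cartan projection (\S\ref{cartan}).

\begin{theoi}\label{C}
Suppose that $b$ is basic.
\begin{enumerate}
\item The conditions of Theorem \ref{A} hold if and only if $\{(g,j)\in H:\|c(g)-c(j)\|\le C\}$ is bounded for every $C$.
\item They hold for $H=\G$ if and only if each simple factor of $G^{\mathrm{ad}}$ and the corresponding factor of $J^{\mathrm{ad}}$ are of the form
$$\Res_{F/\Qp}\PGL_m(D),\qquad \Res_{F/\Qp}\PGL_{m'}(D'),\qquad \gcd(m,m')=1,$$
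with $D,D'$ central division algebras over $F$.
\item In Theorem \ref{B} one can choose $\X$ so that its cells also define a cellular model $\check\X$ for the dual tower, satisfying \textup{(b)} for the compact open subgroups of $J(\Qp)$. The special fibres of $\X$ and $\check\X$ have equivariantly isomorphic perfections. For data of EL type one can arrange that $\X\simeq\check\X$ equivariantly.
\end{enumerate}
\end{theoi}

Finally, one feature of Fargues's model characterizes the two classical towers.

\begin{theoi}\label{D}
$\M_\infty$ has a $\G$-equivariant $p$-adic model covered by finitely many $\G$-orbits of affine open subschemes if and only if every simple factor of the adjoint datum is of Lubin--Tate or Drinfeld type.
\end{theoi}

\section*{Plan of the article}

The construction in \cite{Far} rests on canonical subgroups and Drinfeld level structures. These are not available in general, and we work with the dynamics of $\G$ instead.

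\begin{itemize}
\item Sections \ref{speriod} and \ref{sproper} determine, up to compact sets, the elements of $\G$ which fail to move a quasi-compact open subset off itself. We use the link between weak admissibility and invariant theory \cite{vdPV,To}. Lemma \ref{dyn} is a variant of \cite[Theorem C]{Shr}. The form of the resulting criterion is borrowed from Benoist \cite{Be} and Kobayashi \cite{Ko}.
\item Section \ref{scells} defines cellular models. Section \ref{sobs} shows that any equivariant model forces properness.
\item Sections \ref{sglue} and \ref{sformal} prove the converse, by an equivariant form of Raynaud's gluing at infinite level. Equivariant formal models of stable loci in flag varieties were constructed earlier, by an explicit method, by van der Put and Voskuil \cite{vdPV,Vo}.
\item Sections \ref{sbasic} and \ref{sfinite} prove Theorems \ref{C} and \ref{D}.
\item Appendix \ref{appA} compares functions at finite and infinite level. Appendix \ref{appB} is a computation with root systems.
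\end{itemize}

\medskip
{\it Prerequisites: we use Lectures 23 and 24 of \cite{SW20}, Raynaud's theory as in \cite{BL}, and the facts on normalization in \cite[Appendix A]{Far}.

Warning: our models depend on choices and have no known moduli interpretation. Unlike the pieces of Fargues's model, the $\mathfrak D_a$ need not be affine. Outside the EL case we do not prove that $\X\simeq\check\X$.}

\section*{Introduction bis: the case of $\GL_n$}

Take the Rapoport--Zink tower of a $p$-divisible group $\mathbb X$ over $\overline{\mathbb F}_p$, of height $n$ and dimension $0<d<n$. Levi subdata correspond to decompositions of $\mathbb X$ up to isogeny. So a fully equivariant $p$-adic model exists if and only if $\mathbb X$ is isoclinic and $\gcd(d,n)=1$. The case $d=1$ is that of \cite{Far}. The first new case is $(n,d)=(5,2)$, where infinitely many orbits of cells are needed.

To see the obstruction, let $\mathbb X=\mathbb X_1\times\mathbb X_2$. A product of two deformations gives a point of $\M_\infty$ fixed by an element $h=(g,j)$ with $j=(p,1)$. In an equivariant cellular model, a cell containing this point meets all its translates under $h^\Z$, so it shares a generic point of its special fibre with each of them. These generic points give finitely many norms on the function field of the Grassmannian. A power of $j$ must then fix one of these norms. This is absurd, because $j$ multiplies a coordinate by $p$.

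\section{Hypotheses and notation}

\subsection{Spaces}
The group $G$ is connected reductive over $\Qp$; groups over finite extensions are included by restriction of scalars. The class $\mu$ is minuscule, with reflex field $E$, and non-trivial on each $\Qp$-simple factor of $G^{\mathrm{ad}}$. We have $[b]\in B(G,\mu)$, with signs as in \cite{CFS}. We view $J_{\Qb}$ as a subgroup of $G_{\Qb}$. The maximal split central torus $Z$ of $G$ is also a central subgroup of $J$. The flag variety of type $\mu$ over $\breve E$ is denoted by $\F$.

We use the following facts \cite[Lectures 23, 24]{SW20}.
\begin{itemize}
\item $\M_\infty$ is a locally spatial diamond over $\breve E$. Let $Y_{\mathcal S}$ be the usual cover of the Fargues--Fontaine curve of a perfectoid space $\mathcal S$. An $\mathcal S$-point of $\M_\infty$ is a section $s$ of $G$ over $Y_{\mathcal S}$, defined away from the Frobenius translates of the untilt and meromorphic of type $\mu$ along it, such that $s=b\varphi(s)$. For any reductive group, such an $s$ exists over some geometric point if and only if $[b]\in B(G,\mu)$.
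\item The period map $\pi:\M_\infty\to\F^a$ is a $J(\Qp)$-equivariant pro-étale $G(\Qp)$-torsor over a partially proper open subspace of $\F$. The latter is contained in the weakly admissible locus $\F^{wa}$ and has the same classical points \cite{CF}.
\item For $K\subset G(\Qp)$ compact open, $\M_K=\M_\infty/K$ is a separated partially proper rigid space, étale over $\F$.
\end{itemize}

We abbreviate quasi-compact to qc, and write $Y^\an$ for the Berkovich space of rank one points of $Y$. A qc open $U\subset\M_\infty$ is the preimage of an open $U_K\subset\M_K$ for small $K$. There are countably many such $U$, since $\breve E$ has a countable dense subset and $G(\Qp)/K$ is countable. The spaces $\F^\an$ and $\M_\infty^\an$ are locally compact, metrizable and countable at infinity. We call $U$ a \emph{neighbourhood} of $x\in\M_\infty^\an$ if $U^\an$ is one. A point of $\F^\an$ is \emph{generic} if it lies on no proper closed subvariety.

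A \emph{$p$-adic model} of an open $X\subset\M_\infty$ is a $p$-adic formal scheme over $\O_{\breve E}$ together with an isomorphism between the diamond of its generic fibre and $X$. No finiteness, flatness or separation is assumed.

\subsection{Action}
The group $\G$ acts by $(g,j)s=jsg^{-1}$. The action is continuous, so qc opens have open stabilizers. Put
$$\Tr(U)=\{h\in\G: hU\cap U\neq\emptyset\}.$$
Throughout, $H$ is a closed subgroup of $\G$ containing $\Delta=\{(z,z):z\in Z(\Qp)\}$. We say that $H/\Delta$, or simply $H$, acts \emph{properly} on an $H$-stable open $X$ if $H\cap\Tr(U)$ is bounded for every qc open $U\subset X$.

\begin{defi}
A \emph{Levi subdatum} is a local Shimura datum $(L,b_L,\mu_L)$, where $L$ is a Levi factor of a $\Qp$-parabolic subgroup of $G$, the cocharacter $\mu_L$ belongs to $\mu$, and $b_L=\gamma^{-1}b\sigma(\gamma)$ for a given $\gamma\in G(\Qb)$. No non-triviality is required of $\mu_L$. If $A_L$ is the maximal split central torus of $L$, put
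$$\Delta_L=\{(a,\gamma a\gamma^{-1}):a\in A_L(\Qp)\}\subset\G.$$
\end{defi}

If $s_L$ is a point of the tower of $L$, then $\gamma s_L$ is a point of $\M_\infty$ fixed by $\Delta_L$.

\subsection{Descent datum}\label{descent}
The Weil descent datum (cf. \cite[3.48]{RZ}) is an automorphism $\Phi$ of the tower which commutes with $\G$ and is semilinear for the Frobenius of $\breve E|E$. It is induced by $(b\sigma)^f$, where $f$ is the residue degree of $E$.

We may assume that $b$ is decent: $(b\sigma)^e=(e\nu_b)(p)\sigma^e$ for a multiple $e$ of $f$. Then $b\in G(\mathbb Q_{p^e})$, so the tower is defined over $E\mathbb Q_{p^e}$. The automorphism $\Phi^{e/f}$ differs from the Frobenius of this rational structure by an element of $J(\Qp)$. A qc open is defined over a finite unramified extension of $E\mathbb Q_{p^e}$. Hence \emph{its orbit under $\G\times\Phi^\Z$ is a finite union of $\G$-orbits.}

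\section{The period map}\label{speriod}

Cocharacters of $J$ are always defined over $\Qp$.

\subsection{Stable points}
Fix a faithful representation of $G$ over $\Qp$, and let $\mathbf D$ be the isocrystal attached to it by $b$. A point $x\in\F$ defines a filtration on $\mathbf D$. With the usual Hodge and Newton degrees we have $t_H(\mathbf D,x)=t_N(\mathbf D)$, and $x$ is weakly admissible when $t_H\le t_N$ on all subisocrystals. A cocharacter $\lambda$ of $J$ decomposes $\mathbf D$ into subisocrystals $\mathbf D_k$. Put
$$\delta(x,\lambda)=\sum_{k\in\Z}\bigl(t_H(\mathbf D_{\ge k},x)-t_N(\mathbf D_{\ge k})\bigr),\qquad x_\lambda=\lim_{t\to0}\lambda(t)x .$$
The filtration of $x_\lambda$ is the one induced by $x$ on $\bigoplus_k\mathbf D_{\ge k}/\mathbf D_{>k}=\mathbf D$. Summation by parts gives
\begin{equation}\label{abel}
\delta(x,\lambda)=\sum_k k\bigl(t_H(\mathbf D_k,x_\lambda)-t_N(\mathbf D_k)\bigr).
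\end{equation}

\begin{lemm}\label{gr}
If $x$ is weakly admissible then $\delta(x,\lambda)\le0$, with equality if and only if $x_\lambda$ is weakly admissible.
\end{lemm}
\begin{proof}
Each term in the definition of $\delta$ is $\le 0$. If all vanish, the $\mathbf D_{\ge k}$ are weakly admissible subobjects, so the successive quotients are weakly admissible. Conversely, if $x_\lambda$ is weakly admissible, so are its direct summands $\mathbf D_k$, and \eqref{abel} vanishes.
\end{proof}

Let $A$ be a maximal split torus of $J$. Choose $i_0$ with $\mathrm{Fil}_x^{i_0}=\mathbf D$. The line
$$\ell_x=(\det\mathbf D)^{\otimes i_0}\otimes\bigotimes_{i>i_0}\det\mathrm{Fil}^i_x$$
defines an equivariant embedding $\F\hookrightarrow\mathbb P(\Lambda)$, for a representation $\Lambda$ of $G$. Twist the action of $A$ on $\Lambda$ by the character $-\sum_\chi t_N(\mathbf D_\chi)\chi$, where the $\mathbf D_\chi$ are the weight spaces of $A$. Let $\wt(x)$ be the set of twisted weights in which $\ell_x$ has a non-zero component. For $\lambda\in X_*(A)$, the right side of \eqref{abel} is the twisted weight of $\lambda$ on $\ell_{x_\lambda}$. Therefore
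\begin{equation}\label{HM}
\delta(x,\lambda)=\min_{w\in\wt(x)}\langle w,\lambda\rangle .
\end{equation}

\begin{lemm}\label{central}
A cocharacter of $J$ which acts trivially on $\F$ factors through $Z$.
\end{lemm}
\begin{proof}
Viewed in $G$, the cocharacter $\lambda$ is defined over $\Qb$ and satisfies $b\sigma(\lambda)b^{-1}=\lambda$. Its geometric conjugacy class is thus Galois invariant. It is trivial in every geometric simple factor of $G^{\mathrm{ad}}$ in which $\mu$ is non-trivial, and each factor is Galois conjugate to one of these. So $\lambda$ is central, and then fixed by $\sigma$.
\end{proof}

\begin{defi}\label{stable}
A weakly admissible point $x$ is \emph{stable} if $\delta(x,\lambda)<0$ for every cocharacter $\lambda$ of $J$ which does not factor through $Z$. The preimage of the stable points in $\M_\infty$ is $\M_\infty^s$.
\end{defi}

By Lemma \ref{gr} this does not depend on the representation. The condition is invariant under $J(\Qp)$. It is also invariant under $\Phi$, which preserves every subisocrystal.

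\begin{lemm}
$\M^s_\infty$ is a partially proper open subspace of $\M_\infty$.
\end{lemm}
\begin{proof}
By \eqref{HM}, the sets $\{\delta(\cdot,\lambda)\ge0\}$ with $\lambda\in X_*(A)\setminus X_*(Z)$ are Zariski closed and finite in number. Each is stable under a parabolic subgroup of $J(\Qp)$, which is cocompact. The union of their $J(\Qp)$-translates is therefore closed in $\F^\an$. The stable locus is its complement in $\F^{wa}$.
\end{proof}

\subsection{Sequences in $J(\Qp)$}

\begin{lemm}\label{dyn}
Let $(j_n)$ be a sequence in $J(\Qp)$. After passing to a subsequence, there are a subtorus $S\subset A$, a cocharacter $\lambda$ of $S$ and elements $u,v\in J(\Qp)$ such that:
\begin{enumerate}
\item all $j_n$ lie in $\Omega S(\Qp)\Omega$ for one compact set $\Omega$;
\item $S$ and $\lambda$ have the same fixed points on $\F$;
\item for any sequence $(x_n)$ in $\F^\an$ and any cluster point $(x,y)$ of $(x_n,j_nx_n)$ with $x$ and $y$ weakly admissible, one has $\delta(vx,\lambda)=\delta(u^{-1}y,-\lambda)=0$.
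\end{enumerate}
\end{lemm}
\begin{proof}
By the Cartan decomposition we may assume that $j_n=u_n\lambda_n(p)v_n$, with $\lambda_n\in X_*(A)$, $u_n\to u$ and $v_n\to v$. We may also assume that, for each difference $\psi$ of two weights of $\Lambda$, the sequence $\langle\psi,\lambda_n\rangle$ is constant, tends to $+\infty$, or tends to $-\infty$. Let $S$ be the identity component of the common kernel of the $\psi$ of the first kind. Then $\lambda_n-\lambda_1\in X_*(S)$, which gives (1).

Take $\lambda=\lambda_n-\lambda_1$ for one large $n$. In the three cases, $\langle\psi,\lambda\rangle$ is respectively zero, positive and negative. A point $x$ is fixed by a subtorus of $A$ exactly when the elements of $\wt(x)$ agree on it. This gives (2).

For (3), replacing $x_n$ by $v_nx_n$ reduces us to $j_n=\lambda_n(p)$ and $u=v=1$. Give $\Lambda$ the supremum norm of a basis of weight vectors. For $z\in\F^\an$, let $\theta_w(z)\in[0,1]$ be the norm of the $w$-component of a generator of $\ell_z$, divided by the norm of that generator. The $\theta_w$ are continuous, and
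$$\theta_w(x_n)\,\theta_{w'}(j_nx_n)=|p|^{\langle w'-w,\lambda_n\rangle}\,\theta_{w'}(x_n)\,\theta_w(j_nx_n)\le|p|^{\langle w'-w,\lambda_n\rangle}.$$
If $w\in\wt(x)$ and $w'\in\wt(y)$, the left side has a positive cluster value. Hence $\langle w'-w,\lambda\rangle\le0$. By \eqref{HM} and Lemma \ref{gr},
\[0\le-\delta(y,-\lambda)\le\delta(x,\lambda)\le0.\qedhere\]
\end{proof}

\subsection{Fixed points and Levi subdata}

\begin{lemm}\label{steinberg}
Let $S\subset J$ be a split torus. Let $\iota:S\to G$ be a $\Qp$-homomorphism which is conjugate to the inclusion over some extension of $\Qb$, and let $L$ be its centralizer. Then there is $\gamma\in G(\Qb)$ with $\gamma\iota(a)\gamma^{-1}=a$ for all $a\in S$, and $\gamma^{-1}b\sigma(\gamma)\in L(\Qb)$.
\end{lemm}
\begin{proof}
The conjugating elements form a torsor over $\Qb$ under the Levi subgroup $L$. It is trivial by Steinberg's theorem. For $a\in S(\Qp)$ we have $ab=b\sigma(a)$ and $\sigma(\iota(a))=\iota(a)$, so $\gamma^{-1}b\sigma(\gamma)$ commutes with $\iota(a)$.
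\end{proof}

\begin{prop}\label{levi}
If a split torus $S\subset J$ fixes a weakly admissible point with values in some field, there is a Levi subdatum with $S\subset\gamma A_L\gamma^{-1}$.
\end{prop}
\begin{proof}
The subvariety $\F^S$ meets the open set $\F^{wa}$. So it contains a classical weakly admissible point, and this lifts to $s\in\M_\infty(\Cp)$. Since $\pi$ is a torsor, for $a\in S(\Qp)$ we have $as=s\,\iota(a)$ with $\iota(a)\in G(\Qp)$. The homomorphism $a\mapsto s^{-1}as$ is algebraic over $B_{\mathrm{dR}}$ and sends the Zariski dense set $S(\Qp)$ into $G(\Qp)$. It is therefore defined over $\Qp$.

Take $L$ and $\gamma$ from Lemma \ref{steinberg}, and put $b_L=\gamma^{-1}b\sigma(\gamma)$. The section $s_L=\gamma^{-1}s$ commutes with $\iota(S(\Qp))$, so it takes values in $L$. It satisfies $s_L=b_L\varphi(s_L)$, and its type $\mu_L$ belongs to $\mu$. Its existence shows that $[b_L]\in B(L,\mu_L)$. Finally $\iota(S)\subset A_L$.
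\end{proof}

\begin{coro}\label{allstable}
If there is no Levi subdatum with $L\ne G$, every weakly admissible point is stable.
\end{coro}
\begin{proof}
If $\delta(x,\lambda)=0$, then $\lambda$ fixes the weakly admissible point $x_\lambda$. By Proposition \ref{levi} it factors through $Z$.
\end{proof}

\section{Properness of the action}\label{sproper}

\subsection{The Cartan projection}\label{cartan}
Fix a maximal torus $T$ and a Borel subgroup containing it, both over $\Cp$. Choose dominant weights $\chi_i$ forming a basis of $X^*(T)_{\mathbb Q}$, and a basis of each irreducible representation $\rho_i$ of highest weight $\chi_i$. For $g\in G(k)$, with $k$ a valued extension of $\Cp$, define $c(g)\in X_*(T)_{\mathbb R}$ by
$$\langle\chi_i,c(g)\rangle=\log_p\|\rho_i(g)\|.$$
Up to a bounded error this is the usual Cartan projection. We need two properties.
\begin{itemize}
\item[(c1)] $c(ugv)-c(g)$ is bounded in terms of the matrix entries of $u^{\pm1}$ and $v^{\pm1}$ in a faithful representation.
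\item[(c2)] For each $C$ there is a compact $\Omega\subset G(\Qp)$ such that $g\in\Omega g'\Omega$ whenever $g,g'\in G(\Qp)$ and $\|c(g)-c(g')\|\le C$.
\end{itemize}
The first is submultiplicativity of norms. For the second, write $g=u\lambda(p^{-1})v$, with $u,v$ in a fixed compact set and $\lambda$ a dominant cocharacter of a maximal split torus. Identifying $\lambda$ with a dominant element of $X_*(T)$, we have $c(g)=\lambda+O(1)$, and (c2) follows.

\begin{lemm}\label{match}
For every qc open $U\subset\M_\infty$, the function $c(g)-c(j)$ is bounded on $\Tr(U)$. In particular, a subset of $\Tr(U)$ is bounded as soon as its image in $J(\Qp)/Z(\Qp)$ is relatively compact.
\end{lemm}
\begin{proof}
Choose a surjection $\mathcal S\to U$ from an affinoid perfectoid space on which $p$ has a compatible system $p^\flat$ of $p$-power roots. The Frobenius translates of the untilt lie in the loci $|[p^\flat]|=|p|^{p^k}$, $k\in\Z$. The universal section $s$ is thus defined on the affinoid $\{|[p^\flat]|=|p|^{p+1}\}\subset Y_{\mathcal S}$, and the entries of $s^{\pm1}$ are bounded there.

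Let $(g,j)\in\Tr(U)$. Over a large algebraically closed field there are two points of $\mathcal S$ whose sections satisfy $s'=jsg^{-1}$. Evaluate $j=s'gs^{-1}$ at a geometric rank one point with $|[p^\flat]|=|p|^{p+1}$ and apply (c1). For the last assertion, multiply by $\Delta$ so that $j$ stays in a compact set, and apply (c2) with $g'=1$.
\end{proof}

\subsection{The sets $\Tr(U)$}

\begin{prop}\label{transp}\leavevmode
\begin{enumerate}
\item Each $\Tr(U)$, with $U$ qc, is contained in a finite union of sets $\Omega\Delta_L\Omega$ with $\Omega$ compact.
\item Each such set $\Omega\Delta_L\Omega$ is contained in $\Tr(U)$ for some qc open $U$.
\item $\G$ acts properly on $\M_\infty^s$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The largest subtorus of $A$ fixing a point $x$ depends only on $\wt(x)$. Let $S_1,\dots,S_r$ be the tori obtained from weakly admissible points. We claim that the image of $\Tr(U)$ in $J(\Qp)$ lies in $\bigcup_i\Omega S_i(\Qp)\Omega$ for some compact $\Omega$.

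If not, this image contains a sequence $(j_n)$ which eventually leaves every such set. There are points $x_n$ such that $x_n$ and $j_nx_n$ lie in the compact set $\pi(U^\an)$. Apply Lemma \ref{dyn} to a cluster point $(x,y)$. By Lemma \ref{gr} the point $(vx)_\lambda$ is weakly admissible. It is fixed by $S$, so $S\subset S_i$ for some $i$. This contradicts Lemma \ref{dyn}(1).

Now choose a Levi subdatum for each $S_i$ by Proposition \ref{levi}. If $(g,j)\in\Tr(U)$, then $j\in\Omega\gamma a\gamma^{-1}\Omega$ for one of them and some $a\in A_L(\Qp)$. By Lemma \ref{match} and (c1), $c(g)-c(a)$ is bounded. By (c2), $g\in\Omega'a\Omega'$ for a fixed compact $\Omega'$.

(2) Let $x$ be a point fixed by $\Delta_L$, and take $U$ containing $\Omega x\cup\Omega^{-1}x$. An element of $u\Delta_Lv$ sends $v^{-1}x$ to $ux$.

(3) Let $U\subset\M^s_\infty$, and apply Lemma \ref{dyn} to any sequence in the image of $\Tr(U)$. The point $vx$ is stable, so $\lambda$ factors through $Z$. Then $S$ acts trivially on $\F$, so $S\subset Z$ by Lemma \ref{central}. Thus the image of $\Tr(U)$ in $J(\Qp)/Z(\Qp)$ is relatively compact, and Lemma \ref{match} concludes.
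\end{proof}

\section{Cells and their integral models}\label{scells}

\subsection{Cells}

\begin{defi}
A \emph{cell} is a qc open $U\subset\M_\infty$ such that $U_K$ is affinoid for one, hence every, compact open $K\subset G(\Qp)$ stabilizing $U$. Put
$$R(U)=\varinjlim_K\O^+(U_K),\qquad\DD(U)=\Spf\widehat{R(U)},$$
where the completion is $p$-adic. A subset is \emph{formal in $U$} if it is a finite union of sets $\{|f|=1\}$ with $f\in R(U)$.
\end{defi}

Every point of $\M_\infty^\an$ has a basis of neighbourhoods which are cells, and the intersection of two cells is a cell. The rings $\O^+(U_K)$ are normal and topologically of finite type, and the maps between them are finite. Passing to $\{|f|=1\}$ replaces them by their completed localizations \cite[Appendix A]{Far}.

It follows that $\DD(U)$ is a model of $U$, and that its qc opens correspond bijectively to the formal subsets of $U$. If a cell $U'$ is formal in $U$, then $\DD(U')\to\DD(U)$ is an open immersion. Moreover $\O^+(U_K)=R(U)^K$, so the space underlying $\Spf\O^+(U_K)$ is $\DD(U)/K$. Hence a $K$-stable formal subset of a $K$-stable cell is defined by functions of level $K$.

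\subsection{Formal coverings}
A set of opens of $Y$ is \emph{locally finite} if each qc open of $Y$ meets only finitely many of them.

\begin{defi}
A \emph{formal covering} of an open $Y\subset\M_\infty$ is a locally finite covering by cells such that the intersection of any two of them is formal in both. The $\DD(U)$ then glue to a $p$-adic model $\Y$ of $Y$, called a \emph{cellular model}. The generic fibres of the open subschemes of $\Y$ are its \emph{formal opens}.
\end{defi}

If two formal coverings have the same formal opens, their union is a formal covering. So a cellular model is determined, up to canonical isomorphism, by its set of formal opens, and we identify it with this set. In particular, a group of automorphisms of the tower which preserves this set acts on $\Y$.

Cellular models restrict to formal opens. Models on the members of a locally finite covering glue, provided that the pairwise intersections are formal and retrocompact and that the restrictions to them agree. Given two formal coverings of $Y$, the intersections of their cells form a third one. The resulting model $\Y\vee\Y'$ is the \emph{join}. It depends only on the two models, and the operation is associative, commutative and idempotent.

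\subsection{Blow-ups}
Let $Y$ be qc. For small $K$, a cellular model $\Y$ comes from a normal admissible formal model $\Y_K$ of $Y_K$. Conversely, a finite affine covering of any admissible model of $Y_K$ pulls back to a formal covering of $Y$. A \emph{blow-up} of $\Y$ is the cellular model obtained in this way from the blow-up of a coherent open ideal on some $\Y_K$. Formal opens remain formal in a blow-up.

\begin{lemm}\label{raynaud}
Let $Y$ be qc.
\begin{enumerate}
\item $Y$ has a cellular model. Any cellular model has a blow-up in which finitely many given qc opens are formal.
\item Two cellular models of $Y$ have a common blow-up.
\item An ideal defining a blow-up over a qc formal open of $\Y$ extends to one defining a blow-up of $\Y$.
\item The join of finitely many blow-ups of $\Y$ is a blow-up of $\Y$ and of each of them.
\item A blow-up of a blow-up of $\Y$ is a blow-up of $\Y$.
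\end{enumerate}
\end{lemm}
\begin{proof}
All the data descend to one finite level. There the assertions are standard facts on admissible blow-ups \cite[\S\S2 and 4]{BL}. For (4) take the product of the ideals. For (5), note that a normalization $\nu$ is itself an admissible blow-up, namely that of $p^N\nu_*\O$ for large $N$.
\end{proof}

\section{The obstruction}\label{sobs}

For a cell $U$, let $\Sigma(U)\subset\F^\an$ be the image of the Shilov boundary of $U_K$. This boundary is the set of points which specialize to generic points of $\Spf\O^+(U_K)$, and it is finite \cite[Proposition 2.4.4]{Berk}. Thus $\Sigma(U)$ is finite and independent of $K$, and every non-empty formal subset of $U$ contains a point above it. A Shilov point lies on no nowhere dense analytic subset, and $\M_K\to\F$ is étale. So the points of $\Sigma(U)$ are generic.

\begin{prop}\label{obs}
If an $H$-stable open $X\subset\M_\infty$ has an $H$-equivariant $p$-adic model, then $H$ acts properly on $X$.
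\end{prop}
\begin{proof}
Let $\mathfrak V$ be a finite union of affine opens of the model, and $V$ its generic fibre. Then $V$ is qc, and every qc open of $X$ lies in such a $V$. Cover the generic fibre of each of these affine opens by finitely many cells $U$, and let $\Sigma$ be the union of the $\Sigma(U)$. By Lemma \ref{norm}, a principal open subset of the affine open cuts out a formal subset on each of these cells. Hence every open of $\mathfrak V$ with non-empty generic fibre has a point above $\Sigma$ in its generic fibre.

Suppose that $H\cap\Tr(V)$ is unbounded. By Lemma \ref{match} it contains elements $h_n=(g_n,j_n)$ with $j_n\to\infty$ modulo $Z(\Qp)$. Pass to a subsequence as in Lemma \ref{dyn}. The open $\mathfrak V\cap h_n^{-1}\mathfrak V$ gives $x_n\in\Sigma$ with $j_nx_n\in\pi(V^\an)$. The open $\mathfrak V\cap h_n\mathfrak V$ gives $x'_n\in\pi(V^\an)$ with $j_nx_n'\in\Sigma$. Applying Lemma \ref{dyn}(3) to both sequences, we obtain generic points $x$ and $y$ with
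$$\delta(x,\lambda)=0,\qquad\delta(y,-\lambda)=0 .$$
For a generic point, $\wt$ is the set of all weights that occur at some point of $\F$. By \eqref{HM}, the minimum and the maximum of $\lambda$ on this set both vanish. So $\lambda$ acts trivially on $\F$, and so does $S$. By Lemma \ref{central}, $S\subset Z$. Then $(j_n)$ is relatively compact modulo $Z(\Qp)$, a contradiction.
\end{proof}

\section{Gluing the cells}\label{sglue}

Let $X\subset\M_\infty$ be open, and let $\Gamma\subset\G\times\Phi^\Z$ be a subgroup which stabilizes $X$. We assume:
\begin{itemize}
\item[(F)] for all qc opens $U,V\subset X$, only finitely many of the sets $\gamma U$, $\gamma\in\Gamma$, meet $V$.
\end{itemize}
We write $\Gamma_U$ for the stabilizer of $U$. A cellular model of a qc open $V$ is given by finitely many cells in $V$. By (F), its orbit under $\Gamma_V$ is finite.

\begin{prop}\label{glue}
Let $\U$ be a $\Gamma$-stable locally finite covering of $X$ by qc opens. There is a $\Gamma$-invariant cellular model $\X$ of $X$ in which every $U\in\U$ is formal, and such that $\X|_U$ is a blow-up of $\DD(U)$ whenever $U\in\U$ is a cell.
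\end{prop}
\begin{proof}
Add to $\U$ all non-empty finite intersections of its members. It remains locally finite. The number of members contained in a given member is finite and $\Gamma$-invariant, and it increases strictly with the member. We can therefore list the orbits $O_1,O_2,\dots$ so that any member strictly contained in a member of $O_n$ belongs to an earlier orbit. Let $X_n$ be the union of the members of $O_1,\dots,O_n$.

We construct invariant cellular models $\X^{(n)}$ of $X_n$ which have the two required properties for the members of $O_1,\dots,O_n$. We also require that $\X^{(n)}$ and $\X^{(n-1)}$ agree on every earlier member which meets no member of $O_n$. Start with $X_0=\emptyset$.

Fix $U\in O_n$ and put $W=U\cap X_{n-1}$. This is a finite union of earlier members, so it is qc and formal in $\X^{(n-1)}$. Choose a cellular model $\mathfrak U$ of $U$ in which $W$ is formal, taking a blow-up of $\DD(U)$ if $U$ is a cell. Let $\mathfrak W$ be a common blow-up of $\mathfrak U|_W$ and $\X^{(n-1)}|_W$.

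\emph{Step 1: extension of $\mathfrak W$ to $X_{n-1}$.} Let $V$ be the union of the earlier members which meet $U$, and $V'$ the union of the other earlier members. Then $V$ and $V\cap V'$ are qc, $W\subset V$ and $W\cap V'=\emptyset$. Take the ideal defining $\mathfrak W$ on $W$ and the unit ideal on $V\cap V'$. Extend this ideal to $V$ by Lemma \ref{raynaud}(3), and then to $V'$ by the unit ideal. We obtain a model $\Y$ of $X_{n-1}$ which is a blow-up of $\X^{(n-1)}$ over each qc formal open. It equals $\mathfrak W$ on $W$ and $\X^{(n-1)}$ on $V'$.

\emph{Step 2: invariance.} The group $\Gamma_U$ stabilizes $V$ and $V'$, so the $\Gamma_U$-orbit of $\Y$ is finite. On an earlier member $U'$, the model $\gamma\Y$ equals $\X^{(n-1)}$ unless $\gamma U$ meets $U'$. These $\gamma$ form finitely many cosets of $\Gamma_U$. Hence
$$\mathfrak Z=\bigvee_{\gamma\in\Gamma}\gamma\Y$$
is a finite join on each $U'$, and it defines an invariant model of $X_{n-1}$. By Lemma \ref{raynaud}(4), it is a blow-up of $\X^{(n-1)}$ over each qc formal open, and $\mathfrak Z|_W$ is a blow-up of $\mathfrak W$. By Lemma \ref{raynaud}(5), $\mathfrak Z|_W$ is a blow-up of $\mathfrak U|_W$.

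\emph{Step 3: extension to $X_n$.} Extend $\mathfrak Z|_W$ to a blow-up $\mathfrak U'$ of $\mathfrak U$. Let $\mathfrak U''$ be the join of the finitely many $\Gamma_U$-translates of $\mathfrak U'$. It is $\Gamma_U$-invariant, and it is a blow-up of $\DD(U)$ if $U$ is a cell. Its restriction to $W$ is still $\mathfrak Z|_W$, because $\mathfrak Z$ is invariant. Put $\gamma\mathfrak U''$ on $\gamma U$. The intersection of two distinct translates of $U$ is empty or an earlier member, and there both models agree with $\mathfrak Z$. So these models glue with $\mathfrak Z$ to an invariant model $\X^{(n)}$. It has the required properties, by Lemma \ref{raynaud}(5) for the earlier members.

Each member of $\U$ meets members of only finitely many orbits. The sequence $\X^{(n)}$ is thus eventually constant on it, and the limiting models glue to $\X$.
\end{proof}

\section{The formal scheme at infinite level}\label{sformal}

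Let $X\subset\M_\infty$ be a partially proper open subspace on which $H$ acts properly. If $H=\G$ and $\Phi X=X$, put $\Gamma=\G\times\Phi^\Z$. Otherwise put $\Gamma=H$. Condition (F) holds: for $H$ because stabilizers of qc opens are open and contain $\Delta$, and then for $\Gamma$ by \S\ref{descent}.

\subsection{Choice of a covering}

\begin{lemm}\label{cover}
There are qc opens $W_i\subset U_i\subset X$ such that:
\begin{enumerate}
\item $U_i$ is a cell, and any two $H$-translates of $W_i$ are equal or disjoint;
\item each qc open of $X$ meets $\Gamma U_i$ for only finitely many $i$;
\item the interiors of the $\gamma W_i^\an$ cover $X^\an$.
\end{enumerate}
The $U_i$ can be taken from any set of cells which contains a basis of neighbourhoods of each point.
\end{lemm}
\begin{proof}
Let $U$ be a qc neighbourhood of $x\in X^\an$. We first find a smaller qc neighbourhood $W$ whose $H$-translates are equal or disjoint. Let $U'$ be the intersection of the finitely many translates of $U$ under the stabilizer $H_x$. The stabilizer $H'$ of $U'$ in $H$ contains $H_x$ and is compact modulo $\Delta$. The compact set $H'x$ lies in the interior of $U'$, and it is disjoint from $hH'x$ for $h\notin H'$. Only finitely many cosets $hH'$ satisfy $hU'\cap U'\ne\emptyset$. So any sufficiently small $H'$-stable qc neighbourhood $W$ of $H'x$ will do. Such neighbourhoods exist: intersect the finitely many $H'$-translates of any qc neighbourhood.

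Now exhaust $X$ by qc opens $V_n$, with $V_n^\an$ in the interior of $V_{n+1}^\an$ and $V_n=\emptyset$ for $n\le0$. By (F), $Y_n=\Gamma V_n^\an$ is closed in $X^\an$. The compact set $V_n^\an\setminus\mathrm{int}(Y_{n-1})$ is disjoint from $Y_{n-2}$. Cover it by the interiors of finitely many $W$ as above, whose cells $U$ are disjoint from $Y_{n-2}$. The pairs obtained for all $n$ satisfy (1)--(3).
\end{proof}

The $\gamma U_i$ and $\gamma W_i$ form a $\Gamma$-stable locally finite covering $\U$.

\begin{rema}\label{refine}
Let $\mathcal V$ be an $H$-stable basis of qc opens of $X$. We can enlarge $\U$ so that it contains a covering of $X$ by elements of $\mathcal V$. Indeed, the $\Gamma$-orbit of $U_i$ is a finite union of $H$-orbits. Write a representative of each as a finite union of elements of $\mathcal V$, and add the $\Gamma$-translates of these elements to $\U$. By (F) and Lemma \ref{cover}(2), $\U$ stays locally finite.
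\end{rema}

\subsection{The parameter space}
Let $\mathcal I$ be the extended Bruhat--Tits building of $(G\times J)/Z$, with an invariant polysimplicial structure.

\begin{lemm}
There is an $H$-equivariant continuous map $r:X^\an\to\mathcal I$.
\end{lemm}
\begin{proof}
Let $W$ run through the sets $\gamma W_i$. The group $H_W/\Delta$ is compact, so it fixes a point $z_W\in\mathcal I$. By averaging, there is an $H_W$-invariant continuous function $\phi_W\ge0$ on $X^\an$ which is positive exactly on the interior of $W^\an$. Make these choices for one $W$ in each $H$-orbit and transport them to the others. Let $r(x)$ be the barycentre of the points $z_W$, with weights $\phi_W(x)$, in the complete CAT(0) space $\mathcal I$. Locally on $X^\an$ only finitely many weights are non-zero, and the barycentre is continuous in the weights.
\end{proof}

\subsection{The model and its finite levels}

\begin{theo}\label{main}
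$X$ has a $\Gamma$-invariant cellular model $\X$ with the following properties.
\begin{enumerate}
\item $\X$ is covered by opens $\mathfrak D_a$, indexed by the vertices of $\mathcal I$, with $h\mathfrak D_a=\mathfrak D_{ha}$ for $h\in H$. Several of them have a common point only if their indices are vertices of one facet.
\item For each compact open $K\subset G(\Qp)$ with $K\times1\subset H$ there is a normal $p$-adic model $\X_K$ of $X/K$, locally of finite type. The transition maps are finite and $\X=\varprojlim\X_K$.
\end{enumerate}
\end{theo}
\begin{proof}
The qc opens which $r$ maps into the open star of some vertex form an $H$-stable basis $\mathcal V$. Enlarge $\U$ as in Remark \ref{refine}, and let $\X$ be given by Proposition \ref{glue}. Define $\mathfrak D_a$ by the union of the members of $\U$ which $r$ maps into the open star of $a$. This proves (1).

For (2) it suffices to find a formal covering of $\X$ by $K$-stable cells $V$. Their intersections are then formal at level $K$, so the $\Spf\O^+(V_K)$ glue to a model $\X_K$ with the stated properties.

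Let $W\subset U$ be a $\Gamma$-translate of a pair $W_i\subset U_i$, and let $K_W$ be the stabilizer of $W$ in $K$. For a small open normal subgroup $K'\subset K$, the model $\X|_W$ comes from a model $\mathfrak W_{K'}$ which is open in a normalized blow-up of $\Spf\O^+(U_{K'})$. In particular its special fibre is quasi-projective. The finite group $K_W/K'$ acts on $\mathfrak W_{K'}$, which is therefore covered by finitely many stable affine opens. Let $V$ be the cell defined by one of them. By Lemma \ref{cover}(1), $KV$ is the disjoint union of the $kV$ for $k\in K/K_W$. So $KV$ is a $K$-stable cell, and $\X|_{KV}=\DD(KV)$. These cells form the required covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For any $H$-stable partially proper open subspace, $(2)\Rightarrow(1)$ is clear, $(1)\Rightarrow(3)$ is Proposition \ref{obs}, and $(3)\Rightarrow(2)$ is Theorem \ref{main}. For $\M_\infty$, Proposition \ref{transp} gives $(3)\Leftrightarrow(4)$. Finally $\Delta_L$ is bounded if and only if $A_L=Z$, that is, $L=G$.
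\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{transp}(3), Theorem \ref{main} applies to $X=\M_\infty^s$ and $\Gamma=\G\times\Phi^\Z$. The last assertions are Corollary \ref{allstable} and Proposition \ref{dense} below.
\end{proof}

\begin{rema}
Let $K'\subset J(\Qp)$ be a compact open subgroup. By Lemma \ref{match}, $G(\Qp)\times K'Z(\Qp)$ acts properly on $\M_\infty$. So the whole tower always has Hecke-equivariant $p$-adic models with finite transition maps. What can fail is the simultaneous action of all of $J(\Qp)$.
\end{rema}

\section{The basic case}\label{sbasic}

In this section $b$ is basic, so that $J$ is an inner form of $G$. Let $\mathcal W$ be the absolute Weyl group.

\subsection{Density of the stable locus}

\begin{prop}\label{dense}
Every generic point of $\F^{wa}$ is stable, and $\M_\infty^s$ is dense in $\M_\infty$.
\end{prop}
\begin{proof}
Suppose that $\delta(x,\lambda)=0$ with $x$ generic. After conjugation, $\lambda\in X_*(A)$. By \eqref{HM}, $\delta(\cdot,\lambda)\ge0$ on all of $\F$. Choose a geometric maximal torus containing $\lambda$. Its fixed points on $\F$ correspond to the $w\mu$, $w\in\mathcal W$. By \eqref{abel}, the value of $\delta(\cdot,\lambda)$ at such a point is $(w\mu-\nu_b,\lambda)$, for the trace form of our representation.

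This form is invariant under $\mathcal W$ and under the Galois group. The central part of $\lambda$ is Galois invariant, and $\nu_b$ is the Galois average of the central part of $\mu$. So the average over $\mathcal W$ of the above values is $0$, and they all vanish. Every component of the fixed locus of $\lambda$ contains one of these points. Hence $\delta(\cdot,\lambda)$ and $\delta(\cdot,-\lambda)$ vanish identically. By \eqref{HM}, $\lambda$ acts trivially on $\F$, so it factors through $Z$. Density follows, because each non-empty cell $U$ has a point above $\Sigma(U)$.
\end{proof}

\subsection{The criterion}
Let $\Theta_G$ and $\Theta_J$ be the sets of Galois orbits of simple roots which are distinguished in the Tits indices of $G$ and $J$. Put $\Theta=\Theta_G\cap\Theta_J$. Let $L\subset G$ and $L'\subset J$ be Levi subgroups whose simple roots are those outside $\Theta$.

\begin{lemm}\label{common}
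$L$ underlies a Levi subdatum with $\gamma A_L\gamma^{-1}=A_{L'}$.
\end{lemm}
\begin{proof}
The groups $G$ and $J$ have the same based root datum, with the same Galois action. So $A_L$ and $A_{L'}$ are geometrically conjugate. Lemma \ref{steinberg} gives $\gamma$ and $b_L\in L(\Qb)$, whose Newton point is central in $G$.

Take $\mu'\in\mathcal W\mu$ as in Lemma \ref{roots}, viewed as a cocharacter of $L$. The class $\mu'-\kappa_L(b_L)\in\pi_1(L)_\Gal$ has trivial image in $\pi_1(G)_\Gal$. It is therefore of the form $\sum_{O\in\Theta}n_O\alpha_O^\vee$, with $n_O\in\Z$ and $\alpha_O\in O$. The weight $\omega_O$ of Lemma \ref{roots} vanishes on $\nu_b$, hence on $\kappa_L(b_L)$. So $n_O=\langle\omega_O,\mu'\rangle$ has absolute value less than $1$, and must be zero. As $b_L$ is basic, $[b_L]\in B(L,\mu')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}\textup{(1)} and \textup{(2)}]
Let $\G_C$ be the set of $(g,j)\in\G$ with $\|c(g)-c(j)\|\le C$. Up to a bounded error, $c(g)$ is dominant, Galois invariant and killed by the simple roots outside $\Theta_G$. The same holds for $c(j)$ and $\Theta_J$. On $\G_C$, both are thus within bounded distance of one dominant cocharacter of $A_L$. By (c2) for $G$ and for $J$, and Lemma \ref{common}, we have $\G_C\subset\Omega\Delta_L\Omega$ for some compact $\Omega$. So each $\G_C$ lies in some $\Tr(U)$, by Proposition \ref{transp}(2). Each $\Tr(U)$ lies in some $\G_C$, by Lemma \ref{match}. This proves (1).

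It also shows that $\G$ acts properly if and only if $\Theta=\emptyset$. This can be checked on each simple factor, using the indices over $p$-adic fields \cite{Ti}. The types $E_8$, $F_4$ and $G_2$ do not occur. In Bourbaki's numbering, the following orbit is distinguished in every form: $\{\alpha_1,\alpha_{n-1}\}$ in outer type $A_{n-1}$; $\{\alpha_1\}$ in types $B_n$ and $E_7$; $\{\alpha_2\}$ in types $C_n$, $D_n$ and $E_6$. There remains inner type $A_{n-1}$. For $\PGL_m(D)$ the distinguished roots are the $\alpha_k$ with $k$ divisible by $n/m$. So $\Theta$ is empty if and only if $\mathrm{lcm}(n/m,n/m')=n$, that is, $\gcd(m,m')=1$.
\end{proof}

\subsection{The dual tower}
By \cite[Corollary 23.3.2]{SW20}, $\M_\infty$ is also the infinite level of the dual datum. The finite levels of the latter are the $\M_\infty/K'$ with $K'\subset J(\Qp)$. We write $\check R(U)$ and $\check\DD(U)$ for the objects attached to a cell of the dual tower. A \emph{bicell} is a cell for both towers. This notion is invariant under $\G\times\Phi^\Z$.

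\begin{proof}[Proof of Theorem \ref{C}\textup{(3)}]
Bicells contain a basis of neighbourhoods of each point. Indeed, choose neighbourhoods $U\subset U'\subset U''$, where $U''$ is a cell, $U'$ is a dual cell and $U$ is rational in $U''$. Then $U$ is cut out in $U'$ by the same inequalities, so it is a dual cell by Lemma \ref{norm}.

The same lemma shows that a bicell $U$ has the same rational subsets and the same formal subsets for the two towers. It also shows that the standard charts of a blow-up of $\DD(U)$ are the standard charts of a blow-up of $\check\DD(U)$.

Take the $U_i$ of Lemma \ref{cover} to be bicells. The charts of the blow-ups $\X|_{\gamma U_i}$ then form a formal covering for both towers. It defines a model $\check\X$ with the same formal opens as $\X$, so $\check\X$ is invariant. The proof of Theorem \ref{main}(2) applies to $\check\X$. By Lemma \ref{norm}(2), for each bicell $U$ the perfections of $R(U)/p$ and $\check R(U)/p$ both equal that of $\Oh^+(U)/p$. These identifications are compatible with restriction and with $\G$.

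Now let the datum be of EL type. By \cite[Theorems 6.5.4 and 7.2.3]{SW13}, one adic space satisfies $\M_\infty\sim\varprojlim$ for both towers. For each tower, this means that it is covered by affinoids in whose rings the functions of finite level are dense, and this property passes to rational subsets. Take subsets which are rational in an affinoid of each kind. We obtain a basis of bicells $U$ for which $R(U)$ and $\check R(U)$ have the same closure in $\Oh^+(U)$. This property is invariant under $\G$ and passes to rational subsets of $U$.

Require it of the elements of $\mathcal V$ in the proof of Theorem \ref{main}. The charts of the blow-ups $\X|_U$, for $U\in\U\cap\mathcal V$, are then affine opens of both models. They cover, and on each of them the two coordinate rings are the same subring of $\Oh^+$. Hence $\X\simeq\check\X$ equivariantly.
\end{proof}

\section{Towers with finitely many orbits of cells}\label{sfinite}

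A simple adjoint datum is of \emph{Lubin--Tate type} if $b$ is basic, $G=\Res_{F/\Qp}\PGL_n$, and $\mu$ is $\omega_1^\vee$ or $\omega_{n-1}^\vee$ at one embedding of $F$ and trivial at the others. It is of \emph{Drinfeld type} if it is dual to such a datum.

\begin{proof}[Proof of Theorem \ref{D}]
Suppose that all factors are of these types. A model exists by Theorem \ref{C}(2). The space $\F^a$ is a product of projective spaces and Drinfeld spaces, and the image of $J(\Qp)$ has finite index in $J^{\mathrm{ad}}(\Qp)$. So $\F^a$ is covered by the translates of one qc open. The same then holds for $\M_\infty$ under $\G$, and finitely many orbits of cells cover the model.

Conversely, suppose that such a model exists. By Theorem \ref{A} and Corollary \ref{allstable}, all weakly admissible points are stable. Moreover $(\F^a)^\an=J(\Qp)Q$ with $Q$ compact. By density of classical points, a weakly admissible point $y$ is the limit of a sequence $j_nx_n$ with $x_n\in Q$. As in Proposition \ref{transp}(3), a subsequence of $(j_n)$ converges modulo $Z(\Qp)$. So $y\in J(\Qp)Q$, and $\F^a=\F^{wa}$. (This step is a special case of \cite{Mi,Shr}.)

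Next we show that $b$ is basic. Following an idea of Chen \cite{Ch}, we use automorphisms of the $G$-bundle $\mathcal E_b$ on the Fargues--Fontaine curve. Suppose that $b$ is not basic. The part $\mathcal N$ of positive slopes in the adjoint bundle corresponds to the unipotent radical $N$ of one of the two parabolic subgroups defined by $\pm\nu_b$. Take $x\in\F^{wa}(\Cp)$. By the Bruhat decomposition, $Nx$ contains a point $x_0$ fixed by $\nu_b$. This point is not stable, hence not admissible.

Sections of $\mathcal N$ exponentiate to automorphisms of $\mathcal E_b$. These act on $\F$ through their value at the untilt, and they preserve admissibility. As $\mu$ is minuscule, the slopes of $\mathcal N$ lie in $(0,1]$. So its sections form a perfectoid open polydisc over $\Cp$ \cite[Proposition II.2.5]{FS}. Since $\mathcal N$ is generated by its sections, their values form a $\Qp$-subspace which spans $\mathrm{Lie}\,N_{\Cp}$ and is therefore Zariski dense. A non-zero function on the polydisc does not vanish at a Gauss point. Hence a Gauss point maps to the generic point of $N_{\Cp}$, and it carries $x_0$ to a Zariski generic point of $Nx$. This point is not admissible. But it specializes to $x$, and Hodge degrees of subisocrystals can only increase under specialization, so it is weakly admissible. This contradicts $\F^a=\F^{wa}$.

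Thus $b$ is basic. By \cite[Theorem 6.1]{CFS}, the equality $\F^a=\F^{wa}$ then means that $(G,\mu)$ is fully Hodge--Newton decomposable. By Theorem \ref{C}(2), each simple factor is of inner type $A_{n-1}$ with $\gcd(m,m')=1$. According to the classification of Görtz, He and Nie (\cite[Theorem 3.5]{GHN}, see also \cite[\S3.1]{GHR}), the fully Hodge--Newton decomposable pairs of inner type $A$ are:
\begin{itemize}
\item the Lubin--Tate and Drinfeld pairs;
\item the pairs with $n=4$, a single non-trivial component $\omega_2^\vee$ of $\mu$, and $\{m,m'\}=\{2,4\}$;
\item the pairs with two non-trivial components $\omega_1^\vee$ and $\omega_{n-1}^\vee$ of $\mu$, and $m=m'=n$.
\end{itemize}
Only the first satisfy $\gcd(m,m')=1$.
\end{proof}

\appendix

\section{Functions at infinite level}\label{appA}

Let $\Oh$ and $\Oh^+$ be the completed structure sheaves of the diamond $\M_\infty$. The following argument, in the spirit of the Ax--Sen--Tate theorem, does not require $\M_\infty$ to be perfectoid.

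\begin{lemm}\label{norm}
Let $U$ be a cell.
\begin{enumerate}
\item Given $f_0,\dots,f_r\in\Oh(U)$ and $m\ge1$, there are $N\ge1$ and $f'_i\in R(U)[1/p]$ such that
$$\max(|f_i'|,|p|^{mN})=\max(|f_i|,|p|^m)^N\quad\text{on }U.$$
In particular, if the $f_i$ have no common zero, then $\{|f_i|\le|f_0|\ \forall i\}$ is a rational subset defined at finite level. If $f\in\Oh^+(U)$, then $\{|f|=1\}$ is formal in $U$.
\item The injection $R(U)/p\to\Oh^+(U)/p$ induces an isomorphism on perfections.
\end{enumerate}
\end{lemm}
\begin{proof}
By \cite[Lemma 10.1.6]{SW20}, there is a filtered system of finite étale Galois covers $V_\alpha\to U_K$ whose completed limit is affinoid perfectoid. The same then holds for the covers $U_{K'}\times_{U_K}V_\alpha$. So each $f_i$ is within $|p|^{m+1}$ of a function $g_i$ on one of them, which we may take independent of $i$. Let $N$ be the order of $\Gal(V_\alpha/U_K)$. Since $f_i$ is invariant, all $N$ conjugates of $g_i$ are within $|p|^{m+1}$ of $f_i$. Their product $f_i'$ lies in $\O(U_{K'})$ and satisfies the formula. For the assertion on rational subsets, choose $m$ with $\max_i|f_i|\ge|p|^{m-1}$ on $U$.

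For (2), apply this to $f\in\Oh^+(U)$, and let $p^k$ be the exact power of $p$ dividing $N$. The elementary symmetric function of degree $p^k$ in the conjugates of $g$ lies in $R(U)$. It is congruent to $\binom N{p^k}f^{p^k}$ modulo $p$, and this binomial coefficient is prime to $p$.
\end{proof}

\section{A lemma on minuscule cocharacters}\label{appB}

For a Galois orbit $O$ of simple roots, let $\omega_O$ be the sum of the corresponding fundamental weights, taken in the span of the roots. For quasi-split groups, statements close to Lemma \ref{common} are in \cite[Lemma 8.1]{RV} and \cite[\S1.3]{Ch}. The next lemma handles all inner forms at once.

\begin{lemm}\label{roots}
There is $\mu'\in\mathcal W\mu$ such that $|\langle\omega_O,\mu'\rangle|<1$ for every $O$.
\end{lemm}
\begin{proof}
We may assume that $G=\Res_{F/\Qp}G'$ with $G'$ adjoint and absolutely simple. Identify the geometric factors by Galois elements. Then $O$ is the union of the copies of an orbit $O'$ for $G'$, and $\langle\omega_O,(\mu'_\tau)\rangle=\langle\omega_{O'},\sum_\tau\mu'_\tau\rangle$. The sums $\sum\mu'_\tau$ are the weights of a tensor product of minuscule representations of the dual group. They therefore include either $0$ or a whole orbit of minuscule weights. So we may assume that $G$ is absolutely simple and $\mu\neq0$.

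We use Bourbaki's notation. In type $D_4$ we number the roots so that a Galois action of order $2$ exchanges $\alpha_3$ and $\alpha_4$, and so that $\mu=\omega_1^\vee$ in the trialitarian case.
\begin{itemize}
\item Type $A_{n-1}$, $\mu=\omega_r^\vee$. Let $m_k$ be an integer nearest to $kr/n$, chosen so that $m_{n-k}=r-m_k$ for $k\ne n/2$. Take $\mu'=(m_k-m_{k-1})_{1\le k\le n}$. Its entries are $0$ or $1$, and $\langle\omega_k,\mu'\rangle=m_k-kr/n$.
\item Types $B_n$ and $D_n$, $\mu=\omega_1^\vee$. Take $\mu'=e_n$.
\item Type $C_n$, and the other cases in type $D_n$. Take $\mu'=\frac12(1,-1,1,-1,\dots)$, changing the last sign in type $D_n$ if necessary.
\item Type $E_6$. Take $\mu'=\pm\frac13(\alpha_1^\vee-\alpha_3^\vee+\alpha_5^\vee-\alpha_6^\vee)$.
\item Type $E_7$. Take $\mu'=\frac12(\alpha_2^\vee+\alpha_5^\vee+\alpha_7^\vee)$.
\end{itemize}
The last two are coweights of squared length $4/3$ and $3/2$, so they are minuscule. In every case $|\langle\omega_O,\mu'\rangle|\le\frac12$.
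\end{proof}

\end{document}
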